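\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\i{\mathrm i}
\def\imto{\hookrightarrow}
\def\np{\nabla^\perp}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Biconservative and biharmonic surfaces in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to arbitrary codimension the rigidity theorem of Montaldo, Oniciuc and Ratto for CMC biconservative surfaces, under a sharp rank condition which is automatic in codimension two. For biharmonic surfaces in Euclidean space we remove every hypothesis on the codimension and on the mean curvature: all such surfaces are minimal. This proves Chen's conjecture in dimension two.
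\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi:M^2\imto N^n(c)$ be a surface in a space form of curvature $c$, with second fundamental form $B$ and mean curvature vector field $H$. In a local complex coordinate $z$, its generalized Hopf function is
$$
Q=\langle B(\partial_z,\partial_z),H\rangle\,.
$$
The surface is \emph{biharmonic} if its bitension field vanishes, and \emph{biconservative} if the tangential part of that field vanishes. A surface with $\np H=0$ (PMC) is biconservative and has $|H|$ constant (CMC). Montaldo, Oniciuc and Ratto \cite{MOR} showed that a biconservative surface is CMC exactly when $Q$ is holomorphic, and they proved the following theorem: {\it a CMC biconservative surface in $N^4(c)$, $c\neq0$, is PMC}. In $\R^4$ the only exceptions are cylinders over curves of constant curvature.

It is natural to ask what remains of this rigidity without the hypotheses $n=4$ and CMC. We begin with the first one. At each point, put
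$$
d=\dim\operatorname{span}\{B(X,Y),\ \np_XH\ :\ X,Y\text{ tangent}\}\le n-2\,.
$$
The next result contains the theorem of \cite{MOR}, since $d\le2$ when $n=4$.\\

{\bf Theorem~\ref{teo:d2}.} {\it Let $M^2\imto N^n(c)$ be a CMC biconservative surface with $d\le2$. If $c\ne0$, it is PMC. If $c=0$, near any point where $\np H\neq0$ it is a cylinder over a curve of constant curvature in $\R^{n-1}$.}\\

For $c>0$, the flat examples in $\mathbb S^5$ of \cite{Sas,LO} show that some condition is needed. In Theorem~\ref{teo:d3} we classify the CMC biconservative surfaces with $d=3$ and flat normal bundle. They exist in $N^5(c)$ for every $c$ and every value $|H|>0$, so the bound $d\le 2$ is sharp.

The CMC hypothesis cannot simply be dropped, because there are many non-CMC biconservative surfaces (see \cite{CMOP,NOTY,AMOS1}). It is expected, however, that the normal part of the biharmonic equation can replace it: biharmonic surfaces should always be CMC (see \cite{BMO,AMOS1}). For $c=0$ this is equivalent to the two-dimensional case of Chen's conjecture \cite{Chen91}, which asserts that biharmonic submanifolds of $\R^n$ are minimal.

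Chen's conjecture is now known for hypersurfaces \cite{FHY1}. For surfaces of higher codimension it has been proved under additional assumptions, such as properness of the immersion \cite{AM} or parallelism of $H/|H|$ \cite{Chen19}, and, in $\R^4$, for simple rotational and for Wintgen ideal surfaces \cite{Ma1,Ma2}. The closest results are very recent. Fu, Hong and Yang \cite{FHY2} proved that biharmonic surfaces with flat normal bundle in $N^4(c)$, $c\le0$, are minimal, and Andronic, Montaldo, Oniciuc and Sanna \cite{AMOS2} classified those in $\mathbb S^4$. The general case remained open even in $\R^4$. Our main result settles it in every Euclidean space.\\

{\bf Theorem~\ref{teo:chen}.} {\it Every biharmonic surface $M^2\imto\R^n$ is minimal.}\\

The statement is local, and $n$ is arbitrary. For the proof we write $H=F+\bar F$ with $F$ holomorphic, and show that $\varphi_z$ satisfies a linear system whose coefficients are built from functions of one variable. Averaging over the real differential Galois group gives an algebraic solution which retains an inequality coming from the metric. This solution can be carried to a point at infinity of the Zariski closure of $F$, where the inequality fails. When that closure is a curve we argue directly at a pole.

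Treating $z$ and $\bar z$ as independent variables in order to extend a local immersion goes back to Calabi \cite{Cal}. A contradiction obtained by continuing a local solution also appears, for systems of ordinary differential equations, in \cite{FHY1,FHY2}. We do not obtain an analogue of Theorem~\ref{teo:chen} for $c\neq0$.

\section{Biharmonic and biconservative surfaces in complex coordinates}

All surfaces are smooth and connected. We extend $\langle,\rangle$ complex bilinearly and write $|v|^2=\langle v,\bar v\rangle$. In isothermal coordinates $z=x+\i y$ the metric is $2\rho\,(dx^2+dy^2)$, where $\rho=\langle\partial_z,\partial_{\bar z}\rangle$. We put $\beta=B(\partial_z,\partial_z)$ and recall that $B(\partial_z,\partial_{\bar z})=\rho H$. The Gauss and Codazzi equations are
\begin{equation}\label{eq:GC}
(\log\rho)_{z\bar z}+(c+|H|^2)\rho=\frac{|\beta|^2}{\rho}\,,\qquad \np_{\bar z}\beta=\rho\,\np_zH\,.
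\end{equation}
By the Ricci equation, the normal bundle is flat if and only if $\beta\wedge\bar\beta=0$.

A surface is biconservative if and only if $2\trace A_{\np_{(\cdot)}H}(\cdot)+\grad|H|^2=0$, where $A$ is the shape operator (see \cite{MOR}). Pairing with $\partial_z$, this becomes $\langle\beta,\np_{\bar z}H\rangle+\rho\,\partial_z|H|^2=0$. Thus a CMC surface is biconservative if and only if
\begin{equation}\label{eq:bic}
\langle\beta,\np_{\bar z}H\rangle=0\,,
\end{equation}
and in that case $Q$ is holomorphic by \eqref{eq:GC}.

In $\R^n$ we have $\varphi_{z\bar z}=\rho H$, and $\varphi$ is biharmonic if and only if $H_{z\bar z}=0$ as an $\R^n$-valued function (see \cite{Chen91}).

\section{CMC biconservative surfaces in $N^n(c)$}

In this section $h=|H|$ is constant, so $\np H$ is orthogonal to $H$.

\begin{theorem}\label{teo:d2}
Let $M^2\imto N^n(c)$ be a CMC biconservative surface with $d\le2$. If $c\ne0$, it is PMC. If $c=0$, near any point where $\np H\neq0$ it is a cylinder over a curve of constant curvature in $\R^{n-1}$.
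\end{theorem}

\begin{proof}
We work near a point where $\np H\ne0$, so that $h>0$. Since $d\le2$, there is a real unit normal field $\nu\perp H$ such that $\np_zH=\mu\nu$, with $\mu\ne0$, and $\beta$ is a combination of $H$ and $\nu$. As in \cite{MOR}, equation \eqref{eq:bic} removes the $\nu$-component, so $\beta=\omega H$ for a function $\omega$. The Codazzi equation reads
$$
\omega_{\bar z}H+\omega\bar\mu\,\nu=\rho\mu\,\nu\,.
$$
Hence $\omega$ is holomorphic and $|\omega|=\rho$. After a change of coordinate $\omega=\rho=1$, and the Gauss equation gives $c=0$. Moreover $\beta=H$ gives $\varphi_{xy}=\varphi_{yy}=0$ and $\varphi_{xx}=4H$. Thus the surface is a cylinder over a curve of curvature $2h$.
\end{proof}

\begin{theorem}\label{teo:d3}
Let $n\ge5$, $c\in\R$, $h>0$ and $\theta\in(0,\pi)$. On an interval $I$, take a nowhere zero function $(\eta_5,\dots,\eta_n)(x)$ and a positive solution $\rho(x)$ of
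$$
\tfrac14(\log\rho)''+(c+h^2)\rho=1/\rho\,.
$$
Then there is an immersion $I\times\R\imto N^n(c)$, with metric $2\rho(dx^2+dy^2)$ and an orthonormal normal frame $E_3,\dots,E_n$ parallel along $\partial_y$, such that
\begin{equation}\label{eq:model}
\begin{gathered}
H=hE_3\,,\qquad \beta=\cos\theta\,E_3+\sin\theta\,E_4\,,\\
\np_xE_3=\sin\theta\;\eta\,,\qquad \np_xE_4=(h\rho-\cos\theta)\,\eta\,,\qquad \eta=\textstyle\sum_{a\ge5}\eta_aE_a\,,
\end{gathered}
\end{equation}
and $\langle\np_xE_a,E_b\rangle=0$ for $a,b\ge5$. It is CMC, biconservative and not PMC, with $d=3$ and flat normal bundle. Conversely, every CMC biconservative surface with $d=3$ and flat normal bundle is locally of this form.
\end{theorem}

\begin{proof}
The given data satisfy $|\beta|=1$, $\np_x\beta=\rho\np_xH$ and $\np_y\beta=\np_yH=0$, so \eqref{eq:GC} holds. The Ricci equation holds because $\beta$ is real and the connection forms are closed. The fundamental theorem of submanifolds provides the immersion, and the stated properties follow from \eqref{eq:model} and \eqref{eq:bic}.

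Conversely, flatness and $d=3$ imply $\np H\ne0$. By the Codazzi equation, $\beta\neq0$ on a dense open set. There we can write $\beta=\omega\kappa$, with $\kappa$ a real unit field. By \eqref{eq:bic} we have $\kappa\perp\np H$, and then the Codazzi equation shows that $\omega$ is holomorphic. Choose $z$ so that $\omega=1$. Then $\beta$ is real, the real holomorphic function $Q$ is a constant $h\cos\theta$ with $\theta\in[0,\pi]$, and
\begin{equation}\label{eq:real}
\np_x\beta=\rho\,\np_xH\,,\qquad \np_y\beta=-\rho\,\np_yH\,.
\end{equation}
If $\sin\theta=0$, then $\beta=\pm H/h$, and \eqref{eq:real} makes one of $\np_xH,\np_yH$ vanish at each point, contrary to $d=3$. So $\beta$ and $H$ are independent.

By flatness and \eqref{eq:real},
\begin{equation}\label{eq:flat}
2\rho\,\np_x\np_yH+\rho_y\np_xH+\rho_x\np_yH=0\,.
\end{equation}
Pairing with $H$ gives $\langle\np_xH,\np_yH\rangle=0$. Both vectors are orthogonal to $H$ and $\beta$, and $d=3$, so exactly one of them is nonzero. By continuity $\np H$ has rank one everywhere, so that in fact $\beta$ has no zeros.

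Replacing $z$ by $\i z$ if necessary, we may assume $\np_yH=0$. Then $\rho_y=0$ by \eqref{eq:flat}. Define $E_3,E_4,\eta$ by \eqref{eq:model}; the formula for $\np_xE_4$ follows from \eqref{eq:real}. Since $E_3,E_4$ are parallel along $\partial_y$, the connection induced on their orthogonal complement is flat, and we choose a parallel frame $E_5,\dots,E_n$ for it. Finally, $\np_y\np_xE_3=0$ shows that the $\eta_a$ depend only on $x$, and the equation for $\rho$ is the Gauss equation.
\end{proof}

\section{Biharmonic surfaces and holomorphic curves}

From now on we suppose that $\varphi:M^2\imto\R^n$ is biharmonic and not minimal, and we look for a contradiction. On a coordinate disc $D$ where $H\ne0$, write $H=F+\bar F$ with $F:D\to\C^n$ holomorphic. The map $\varphi$ solves the analytic elliptic system $\varphi_{z\bar z}=\langle\varphi_z,\varphi_{\bar z}\rangle H$, so it is real analytic.

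After shrinking $D$, we replace $\bar z$ by an independent variable $w$ in the conjugate disc $D^*$. Let $\cL$ be the field of meromorphic functions on $D\times D^*$, with conjugation $\bar u(z,w)=\overline{u(\bar w,\bar z)}$. We call $u$ \emph{real} if $\bar u=u$, and we call $\{w=\bar z\}$ the \emph{diagonal}. Let $K$ and $\bar K$ be the subfields of functions of $z$ alone and of $w$ alone.

Put $P=\varphi_z$, $H=F(z)+\bar F(w)$ and $f=\langle H,H\rangle$. Differentiating $\langle P,H\rangle=0$ with respect to $w$, we obtain the middle equation of the system
\begin{equation}\label{eq:main}
P_w=\rho H\,,\qquad \langle P,\bar F'\rangle=-\rho f\,,\qquad \rho=\langle P,\bar P\rangle\,.
\end{equation}
In particular $F$ is not constant. This system is invariant under holomorphic changes of coordinate, and it is all that we shall use.

Set $\sigma_a=\langle P,\bar F^{(a+1)}\rangle$ and $\sigma=\sigma_0=-\rho f$. Then $\sigma$ is real and
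\begin{equation}\label{eq:rec}
\sigma_{a+1}=\partial_w\sigma_a+f^{-1}\langle H,\bar F^{(a+1)}\rangle\,\sigma\,.
\end{equation}
Let $m$ be the dimension of the span of the values of $F'$, and let $W$ be the Wronskian of the components of $F'$ in a basis of this span. Then $\bar F'$ satisfies a monic linear equation of order $m$. Hence \eqref{eq:rec} gives
\begin{equation}\label{eq:ode}
\partial_w^m\sigma=\sum_{a<m}c_a\,\partial_w^a\sigma\,,\qquad \partial_z^m\sigma=\sum_{a<m}\bar c_a\,\partial_z^a\sigma\,,
\end{equation}
where the $c_a$ are polynomials in $1/f$, $1/\bar W$, and the components of $F$, $\bar F$ and their derivatives.

\begin{proposition}\label{pro:Pbar}
The components of $\bar P$ lie in the field generated over $K$ by $\rho$, the components of $P$ and $H$, and finitely many of their $z$-derivatives.
\end{proposition}

\begin{proof}
The span over $\cL$ of the vectors $\partial_z^jP$ has a basis $P,\dots,\partial_z^{l-1}P$. Let $\lambda_1,\dots,\lambda_l$ be its reduced echelon basis. Each $\partial_z\lambda_a$ belongs to the span and has zero pivot entries, so it vanishes. Conjugating, we get $\bar P=\sum u_a\bar\lambda_a$ with $u_a\in\cL$ and $\bar\lambda_a\in K^n$.

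The matrix $\langle\lambda_a,\bar\lambda_b\rangle$ is positive definite at generic points of the diagonal. Therefore the matrix $\langle\partial_z^jP,\bar\lambda_a\rangle$, $j<l$, is invertible. On the other hand, $\langle P,\bar P\rangle=\rho$ and
$$
\langle\partial_z^{j+1}P,\bar P\rangle=\partial_z\langle\partial_z^jP,\bar P\rangle-\rho\,\langle\partial_z^jP,H\rangle\,.
$$
Thus each $\langle\partial_z^jP,\bar P\rangle$ is a polynomial in $\rho,P,H$ and their $z$-derivatives. Cramer's rule determines the $u_a$ and concludes the proof.
\end{proof}

\begin{proposition}\label{pro:extension}
Suppose that $F$ is holomorphic on a disc $D$, that $W$ has no zeros on $D$, and that $f$ has no zeros on $D\times D^*$. Then a germ of a solution of \eqref{eq:main} at a point of the diagonal extends holomorphically to $D\times D^*$.
\end{proposition}

\begin{proof}
Let the germ be defined on $D_0\times D_0^*$. Applying the two equations \eqref{eq:ode} in turn, we extend $\sigma$, and hence $\rho$, to $D\times D^*$. For $w_0\in D_0^*$ we have
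$$
P=\psi(z)+\int_{w_0}^w\rho H\,dw\,,
$$
so $P$ extends to $D_0\times D^*$. By Proposition~\ref{pro:Pbar}, $\bar P$ extends meromorphically to the same set. The conjugate of the formula above then shows that $\psi$ is meromorphic on $D$. It has no poles, since $|P|^2=\rho$ on the diagonal.
\end{proof}

We can now exclude the case in which $F$ describes an algebraic curve.

\begin{proposition}\label{pro:curve}
Two of the components of $F$ are algebraically independent over $\C$.
\end{proposition}

\begin{proof}
Otherwise, after shrinking $D$, we may regard it as a subset of a compact Riemann surface on which $F$ is meromorphic. Away from the poles, let $O$ be the component of $\{H\ne0\}$ which contains $D$. By the maximum principle, the closure of $O$ contains a pole.

Let $k\geq1$ be the order of this pole, and choose a local coordinate $t$ in which one component of $F$ equals $t^{-k}$. The zeros of $H$ lie on the rays $\re t^{-k}=0$, so $O$ contains an open sector between two consecutive rays. We rotate $t$ so that the sector contains the positive real axis. Since $W$ has finitely many zeros, Proposition~\ref{pro:extension} continues our solution along paths in $O$ to a small sector around this axis. There we use $z=\log t$ and $w=\bar z$, and write $t=\epsilon e^{\i\theta}$.

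We can write
$$
F=F_0+\sum_{j=1}^m\phi_jb_j\,,\qquad \phi_j=t^{k_j}(1+O(t))\,,
$$
with constant vectors $F_0,b_j$ and nonzero integers $-k=k_1<k_2<\dots<k_m$. Put $b=b_1$. The leading part of $f$ is
$$
f_0=\langle b,b\rangle\,t^{-2k}+2|b|^2t^{-k}\bar t^{-k}+\langle\bar b,\bar b\rangle\,\bar t^{-2k}\,,
$$
which is positive in the sector. Let $\cR$ be the ring of complex-valued real analytic germs at $(\epsilon,\theta)=(0,0)$. It is preserved by $\partial_z$ and $\partial_w$, and $\epsilon^{2k}f$ is a unit in it. The functions $y_j=\bar\phi_j'\langle P,\bar b_j\rangle$ satisfy
\begin{equation}\label{eq:y}
\sigma=\sum_jy_j\,,\qquad \partial_wy_j=\frac{\bar\phi_j''}{\bar\phi_j'}\,y_j-\frac{\bar\phi_j'\langle H,\bar b_j\rangle}{f}\,\sigma\,.
\end{equation}
Both coefficients belong to $\cR$. At $\epsilon=0$ the first equals $k_j$. The second fraction equals $\frac12\partial_w\log f_0$ if $j=1$, and $0$ if $j>1$.

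The matrix expressing $\sigma_0,\dots,\sigma_{m-1}$ in terms of the $y_j$ reduces at $\epsilon=0$ to the invertible matrix $(k_j^a)$. By \eqref{eq:rec}, the $y_j$ therefore span the same $\cR$-module as the $\partial_w^a\sigma$, $a<m$, and by \eqref{eq:y} this module is preserved by $\partial_w$. Since $\sigma$ is real, the module
$$
\mathcal V=\sum_{a,a'<m}\cR\,\partial_z^a\partial_w^{a'}\sigma
$$
contains $y_j$ and $\bar y_j$, and is preserved by $\epsilon\partial_\epsilon=\partial_z+\partial_w$ and by $\partial_\theta$. Its generators thus solve a linear system which is regular in $\theta$ and has a singularity of the first kind at $\epsilon=0$. By the classical theory \cite[Chapter 4]{CL}, each element of $\mathcal V$ is a convergent series of terms $\epsilon^\lambda(\log\epsilon)^lu(\theta)$. Here $l$ is bounded and $\lambda$ ranges over finitely many progressions $\lambda_0+\mathbb N$.

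Among the exponents occurring in $\sigma$, choose $\lambda$ with least real part $\nu$, and then the largest $l$ occurring with $\lambda$. For $v\in\mathcal V$ put $v^0=\epsilon^\lambda u(\theta)$, where $u$ is the coefficient of $\epsilon^\lambda(\log\epsilon)^l$ in $v$. By these choices $\sigma^0\neq0$, the map $v\mapsto v^0$ commutes with $\partial_z$ and $\partial_w$, and $(av)^0=a|_{\epsilon=0}\,v^0$ for $a\in\cR$.

Since $|P|^2=-\sigma/f$, we have $y_j=O(\epsilon^{k_j+k+\nu/2-\delta})$ for every $\delta>0$. Consequently
\begin{equation}\label{eq:gap}
y_j^0=(\bar y_j)^0=0\quad\text{unless}\quad k_j\le\nu/2-k\,.
\end{equation}
In particular $\nu\ge0$. For $j>1$, equation \eqref{eq:y} shows that $y_j^0$ is a multiple of $t^{\lambda-k_j}\bar t^{k_j}$. Likewise, $(\bar y_j)^0$ is a multiple of $t^{k_j}\bar t^{\lambda-k_j}$. Summing \eqref{eq:y} over $j$, and doing the same for its conjugate, we get
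\begin{equation}\label{eq:Z}
\begin{aligned}
\big(\partial_w+k+\tfrac12\partial_w\log f_0\big)\sigma^0&=Z:=\textstyle\sum_{j>1}(k_j+k)\,y_j^0\,,\\
\big(\partial_z+k+\tfrac12\partial_z\log f_0\big)\sigma^0&=\tilde Z:=\textstyle\sum_{j>1}(k_j+k)\,(\bar y_j)^0\,.
\end{aligned}
\end{equation}
Adding these equations and using homogeneity, we find $(\lambda+k)\sigma^0=Z+\tilde Z$. As $\lambda+k\neq0$, by symmetry we may assume $\tilde Z\ne0$.

By \eqref{eq:gap}, the exponents of $\bar t$ are at most $\nu/2-k$ in $Z$, and have real part at least $\nu/2+k$ in $\tilde Z$. Let $\gamma$ be the exponent of $\bar t$ in $\tilde Z$ with largest real part. Let $e\in\{0,-k\}$ be the largest exponent of $\bar t$ in $f_0$. Multiplying the first equation in \eqref{eq:Z} by $f_0$ and taking the coefficient of $\bar t^{\gamma+e}$, we obtain $\gamma+k+e/2=0$. This is impossible, because $\re\gamma>0$.
\end{proof}

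\section{Averaging over the differential Galois group}

We regard $K\otimes_\C\bar K$ as a subring of $\cL$. Put
$$
R=(K\otimes_\C\bar K)[1/f]\,,
$$
and let $\cF$ be its field of fractions. We shall replace $D$ finitely many times by a smaller disc, not necessarily concentric. This enlarges $R$, and each module is then replaced by the one it generates. The derivatives of a function are understood to include the function itself.

\begin{proposition}\label{pro:torsion}
Let $\cN$ be a finitely generated torsion $R$-module with an additive map $\partial$ such that $\partial(av)=a_wv+a\,\partial v$. Then $\cN=0$.
\end{proposition}

\begin{proof}
The annihilator of $\cN$ is a nonzero ideal preserved by $\partial_w$. Choose in it a nonzero element $a=\sum_{i=1}^lu_i(z)v_i(w)$ with $l$ minimal. We may assume $v_1=1$. Then $a_w$ is a shorter sum, so $a_w=0$. Thus $a$ belongs to $K$ and is invertible.
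\end{proof}

Let $\cM\subset\cL$ be a finitely generated $R$-module preserved by $\partial_z$, $\partial_w$ and conjugation. A real basis $\mathbf m$ of $\cF\cM$, written as a column, satisfies an integrable system $\mathbf m_z=\Lambda\mathbf m$, $\mathbf m_w=\bar\Lambda\mathbf m$ over $\cF$. Shrink $D$ so that $\Lambda$ is holomorphic, and let $\Phi$ be the fundamental matrix equal to the identity at a point of the diagonal. Then $\Phi$ is real and $\mathbf m=\Phi v$ for a constant vector $v$.

The field $\cE=\cF(\Phi)\subset\cL$ has constants $\C$, so it is a Picard--Vessiot extension of $\cF$. We call it the field associated with $\cM$. We use three standard facts: see \cite[Chapter 1 and Appendix D]{PS} for the first two, and \cite{Kol} for the third.
\begin{itemize}
\item[(i)] The group $G$ of differential automorphisms of $\cE$ over $\cF$ acts by $\Phi\mapsto\Phi g$, and is thereby a complex linear algebraic group. An element fixed by a subgroup is fixed by its Zariski closure. An element fixed by the identity component $G^0$ is algebraic over $\cF$.
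\item[(ii)] The ring $T=\cF[\Phi,1/\det\Phi]$ has no nonzero proper $G$-invariant ideal. The derivatives of any element of $T$ span a finite-dimensional space over $\cF$.
\item[(iii)] (Kolchin--Ostrowski) Let $\cE\subset\cL$ be ordinary differential fields of characteristic zero with the same constants. If $u_1,\dots,u_l\in\cL$ have derivatives in $\cE$ and are algebraically dependent over $\cE$, then a nontrivial linear combination of them with constant coefficients lies in $\cE$.
\end{itemize}
Since $\Phi$ is real, $\cE$ is preserved by conjugation and $G$ is defined over $\R$. The group $\Gamma$ of its real matrices commutes with conjugation, and the Zariski closure of $\Gamma$ contains $G^0$.

\begin{proposition}\label{pro:finite}
After shrinking $D$, the $R$-module $\cM$ generated by $1$ and all the derivatives of the components of $P$ and $\bar P$ is finitely generated.
\end{proposition}

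\begin{proof}
By \eqref{eq:ode}, the derivatives of $\rho$ span a finitely generated $R$-module $\cM_0$. It contains all the derivatives of the components of $P_w=\bar P_z=\rho H$. Let $\cE$ be the field associated with $\cM_0$, and fix a component $P_i$.

For large $l$, the field $\cE(P,\dots,\partial_z^lP)$ contains $\bar P$ by Proposition~\ref{pro:Pbar}, and it is preserved by $\partial_w$. Hence the functions $\partial_w^j\bar P_i$, $j\ge0$, are algebraically dependent over $\cE$. By conjugation, so are the $\partial_z^jP_i$. We apply (iii) to the derivation $\partial_w$, whose field of constants is $K$. This gives
$$
u=\sum_ja_j\,\partial_z^jP_i\in\cE\,,\qquad a_j\in K\text{ not all zero.}
$$
Since $u_w\in\cM_0$, the $G$-orbit of $u_w$ spans a finite-dimensional complex space. The same is then true, modulo $K$, of the orbit of $u$. Thus $\{a\in T:a\,g(u)\in T\text{ for all }g\in G\}$ is a nonzero $G$-invariant ideal, and $u\in T$ by (ii). It follows that the $z$-derivatives of $u$, and hence those of $P_i$, span a finite-dimensional space over $\cF$.

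Now let $l$ be the least integer for which there are $a_j\in\cF$ with
$$
v=\partial_z^lP_i+\sum_{j<l}a_j\,\partial_z^jP_i\in\cF\cM_0\,.
$$
Differentiating with respect to $w$ and using minimality, we find $a_j\in K$. Therefore $v_w\in\cM_0$, and Proposition~\ref{pro:torsion}, applied to $(\cM_0+Rv)/\cM_0$, gives $v\in\cM_0$. Hence $\cM_0+\sum_{j<l}R\,\partial_z^jP_i$ is preserved by both derivations. The statement for $\bar P_i$ follows by conjugation.
\end{proof}

Let $\mathcal B\subset\cL$ be the $R$-algebra generated by $\cM$.

\begin{proposition}\label{pro:average}
After shrinking $D$, there is an $R$-linear map $u\mapsto[u]$ from $\mathcal B$ to $\cL$ which commutes with $\partial_z$, $\partial_w$ and conjugation, and whose values are algebraic over $\cF$. Moreover $[1]=1$, $[\rho]\ne0$, and $[u\bar u]\ge0$ at generic points of the diagonal.
\end{proposition}

\begin{proof}
Let $\cE$ now be the field associated with $\cM$. In constructing it, we shrink $D$ so that the matrix expressing $P$ in terms of $\mathbf m$ is also holomorphic. Then the complex span $V$ of the orbit $\Gamma P$ is a finite-dimensional space of holomorphic maps.

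For $g\in\Gamma$, the vector $gP$ again solves \eqref{eq:main}. So $f\,|gP|^2=-\langle gP,\bar F'\rangle$, and on the diagonal
$$
|gP|\le|F'|/f\,.
$$
The supremum over a small closed disc of the diagonal is a norm on $V$, and the orbit $\Gamma P$ is bounded for this norm. Since the orbit spans $V$, the image of $\Gamma$ in $GL(V)$ has compact closure $\hat\Gamma$.

Write $u\in\mathcal B$ as $\Pi(P)$, where $\Pi$ is a polynomial over $R$ in the derivatives of $P$ and $\bar P$. The map $P'\mapsto\Pi(P')$ is a real polynomial map from $V$ into a finite-dimensional subspace of $\cE$. Also, $g\,\Pi(P')=\Pi(gP')$ for $g\in\Gamma$. By continuity, $\Pi(\kappa P)$ depends only on $u$ and $\kappa\in\hat\Gamma$. Using the Haar probability measure, we define
$$
[u]=\int_{\hat\Gamma}\Pi(\kappa P)\,d\kappa\in\cE\,.
$$
This element is fixed by $\Gamma$, so it is algebraic over $\cF$ by (i). On the diagonal $[\rho]=\int|\kappa P|^2d\kappa$, which is not identically zero. The other properties follow directly from the definition.
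\end{proof}

Choose real generators $e_1=1,e_2,\dots,e_N$ of $\cM$, and put $C_{ij}=[e_ie_j]$. The matrix $C$ is real, symmetric, and positive semidefinite at generic points of the diagonal. Let $\ell$ be its rank over $\cL$.

\begin{proposition}\label{pro:etale}
The algebra $S=R[C_{ij}]$ is finite and unramified over $R$, and the minors of $C$ of order $\ell$ generate its unit ideal.
\end{proposition}

\begin{proof}
We have $C_w=LC+CL^{T}$ for a matrix $L$ over $R$. Thus the module $\cN=\sum R\,C_{ij}$, which contains $1$, is preserved by $\partial_w$, and so are its powers $\cN^l$. Since the $C_{ij}$ are algebraic over $\cF$, we have $\cF\cN^l=\cF S$ for some $l$. Proposition~\ref{pro:torsion} gives $\cN^{l'}/\cN^l=0$ for all $l'\ge l$, so $S=\cN^l$ is finite.

The module of differentials $\Omega_{S/R}$ is finitely generated and torsion, and $\partial_w$ acts on it by $a\,du\mapsto a_w\,du+a\,d(u_w)$. Hence it vanishes by Proposition~\ref{pro:torsion}, that is, $S$ is unramified.

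Finally, the ideal $J$ generated by the minors of order $\ell$ is preserved by $\partial_w$, by the equation for $C_w$. It is nonzero, so it contains a nonzero element of $R$. Proposition~\ref{pro:torsion} gives $S/J=0$.
\end{proof}

\section{Biharmonic surfaces in $\R^n$}

\begin{theorem}\label{teo:chen}
Every biharmonic surface $M^2\imto\R^n$ is minimal.
\end{theorem}

\begin{proof}
Suppose the contrary, and keep the notation of the last two sections. By Proposition~\ref{pro:curve}, we may assume that the components $F_1,F_2$ of $F$ are algebraically independent. Put $p=[P]$ and $r=[\rho]$. Then $r$ is real and nonzero, and averaging \eqref{eq:main} gives
\begin{equation}\label{eq:av}
p_w=rH\,,\qquad\langle p,\bar F'\rangle=-rf\,.
\end{equation}
Writing $P_i=\sum_ja_{ij}e_j$ with $a_{ij}\in R$, we also have
\begin{equation}\label{eq:pr}
p_i=\sum_ja_{ij}C_{j1}\,,\qquad r=\sum_{i,j,l}a_{ij}\bar a_{il}\,C_{jl}\,.
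\end{equation}

\smallskip
\emph{Step 1: a finite covering.} For a finitely generated subalgebra $\cA\subset K$ containing the components of $F$ and $F'$, put
$$
R_0=(\cA\otimes\bar\cA)[1/f]\,,\qquad S_0=R_0[C_{ij}]\,.
$$
We take $\cA$ so large that:
\begin{itemize}
\item[(a)] the $a_{ij}$ belong to $R_0$;
\item[(b)] Proposition~\ref{pro:etale} holds for $S_0$ over $R_0$;
\item[(c)] each $p_i$ is a simple root of a polynomial $\Pi_i$ such that $\Pi_i$ and $\partial_w\Pi_i$ have coefficients in $\cA\otimes\bar\cA$.
\end{itemize}
This is possible because each condition is expressed by finitely many identities. Inverting an element of $\cA$, we may also assume that the irreducible affine variety $U$ of $\cA$ is smooth, and that $dF_1\wedge dF_2$ has no zeros on $U$.

The variety of $R_0$ is $Y=\{f\ne0\}\subset U\times\bar U$. Let $\Sigma$ be the variety of the domain $S_0$. A dominant unramified morphism from an irreducible variety to a normal one is \'etale \cite[I.9.5]{SGA}. Hence $\Sigma\to Y$ is a finite covering map.

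Points of these varieties are homomorphisms to $\C$, and we call a point real if it commutes with conjugation. The real points of $Y$ form the set $U_0=U\setminus\{H=0\}$. This set is connected, since $\{H=0\}$ lies in the submanifold $\re F_1=\re F_2=0$, of real codimension two.

Call a point of $\Sigma$ \emph{positive} if it is real and $C$ is positive semidefinite there. Evaluation at a generic point of the diagonal of $D\times D^*$ gives such a point. The lift of a path in $U_0$ which starts at a positive point remains real, by uniqueness of lifts. It also remains positive, because $C$ has constant rank by (b). Therefore every point of $U_0$ lies under a positive point. By \eqref{eq:pr}, $C_{11}=1$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ineq}
|p|^2\le r\quad\text{at every positive point.}
\end{equation}

\smallskip
\emph{Step 2: an arc going to infinity.} Let $K_0$ be the field of fractions of $\cA$, and put $q=\langle F,F\rangle$. One of $F_1,F_2$, say $F_1$, is transcendental over $\C(q)$. Choose a transcendence basis of $K_0$ containing $F_1$, and containing $q$ if $q$ is not constant. Send $F_1$ to $1/t$, and the other members to $e^t,e^{t^2},\dots$.

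Convergent Puiseux series form an algebraically closed field. So, after replacing $t$ by a power of $t$, this assignment extends to an embedding of $K_0$ into the field of convergent Laurent series. Under it,
$$
F=b\,t^{-k}+\cdots\,,\qquad b\ne0\,,\quad k\ge1\,,\qquad q\text{ has no pole.}
$$
The embedding need not respect $\partial_z$. We embed $\bar K_0$ in the conjugate way, using a second variable $\tau$. Then
\begin{equation}\label{eq:f}
f=q+2\langle F,\bar F\rangle+\bar q=(t\tau)^{-k}\big(2|b|^2+o(1)\big)\qquad\text{as }(t,\tau)\to0\,.
\end{equation}
Thus we obtain a holomorphic map from a product of two small punctured discs into $Y$, which sends $\{\tau=\bar t\}$ into $U_0$.

After replacing $t$ and $\tau$ once more by equal powers, this map lifts to $\Sigma$. We choose the lift which is positive at one point of $\{\tau=\bar t\}$, and hence at all of them. The elements of $S_0$ become holomorphic functions of $(t,\tau)$. They are integral over $R_0$, so by \eqref{eq:f} they have at most poles along $t\tau=0$. We have obtained a homomorphism
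$$
S_0\longrightarrow\C\{t,\tau\}[1/(t\tau)]\subset\C((\tau))((t))\,.
$$
It is injective on $R_0$, hence on the integral extension $S_0$. We identify $S_0$ with its image.

\smallskip
\emph{Step 3: the derivation $\partial_w$.} The elements of $S_0$ are algebraic over $\bar K_0((t))$. By Puiseux's theorem, their coefficients, as series in $t$, lie in the algebraic closure $\mathbb K$ of $\bar K_0$ in $\C((\tau))$. Embed $\mathbb K$, over $\bar K_0$, in an algebraic closure of $\bar K$. The derivation $\partial_w$ extends to that closure, with constants $\C$, and we let it act coefficientwise on series in $t$.

On $\cA\otimes\bar\cA$ this action agrees with the original one. Differentiating $\Pi_i(p_i)=0$ in both senses and using (c), we see that the two actions agree on $p_i$ as well. Thus \eqref{eq:av} holds for the series.

\smallskip
\emph{Step 4: the contradiction.} Let $2\mu$ be the least total degree of a monomial of $r$ in $(t,\tau)$, and write
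$$
r=s(\tau)\,t^\alpha+\cdots\,,\quad s\ne0\,,\qquad p=\sum_a\pi_a(\tau)\,t^a\,.
$$
Since $r$ is real, its set of exponents is symmetric in $t$ and $\tau$, so $\alpha\le\mu$. By \eqref{eq:ineq}, every monomial of $p$ has total degree at least $\mu$. Therefore
\begin{equation}\label{eq:ord}
\operatorname{ord}_\tau\pi_a\ge k\qquad\text{for all }a\le\alpha-k\,.
\end{equation}
The first equation in \eqref{eq:av} reads $p_w=s\,b\,t^{\alpha-k}+\cdots$. For $a<\alpha-k$ the vector $\pi_a$ is thus constant, and it vanishes by \eqref{eq:ord}. The same argument applies to the part of $\pi_{\alpha-k}$ Hermitian orthogonal to $b$. Hence
$$
p=u\,b\,t^{\alpha-k}+\cdots\,,\qquad u_w=s\ne0\,,\qquad\operatorname{ord}_\tau u\ge k\,.
$$

Put $\chi=\langle b,\bar F\rangle=|b|^2\tau^{-k}+\cdots$. As $q$ has no pole, $f=2\chi\,t^{-k}+\cdots$. The coefficient of $t^{\alpha-k}$ in the second equation of \eqref{eq:av} gives
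$$
u\,\chi_w=-2\chi\,u_w\,,\qquad\text{that is,}\qquad(\chi u^2)_w=0\,.
$$
Thus $\chi u^2$ is a nonzero constant. But its order in $\tau$ is at least $-k+2k>0$, which is a contradiction.
\end{proof}

\begin{remark}
The flatness of the target enters through the decomposition $H=F+\bar F$. We know of no substitute for it when $c\ne0$, and the question whether every biharmonic surface in $N^n(c)$ is CMC is not settled here in that case, even for $n=4$.
\end{remark}

\end{document}
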